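\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\lss}{\lessapprox}
\newcommand{\half}{\tfrac12}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\DeclareMathOperator{\arsinh}{arsinh}

\title{The Piltz divisor problem for five to eight factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Piltz divisor problem concerns the least exponent $\alpha_k$ in the error term for the sum of the $k$-fold divisor function. Heath-Brown deduced from his twelfth moment estimate that $\alpha_k\le(3k-4)/(4k)$ for $4\le k\le8$. We lower this exponent for $k=5,6,7,8$. The same improvement holds for the abscissa at which the $k$-th moment of the Riemann zeta function is known to be $O(T^{1+\e})$. The main tool is an estimate for bilinear exponential sums over arbitrary separated sets, for phases of non-vanishing Blaschke curvature.
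\end{abstract}
\maketitle

\section{Introduction}

Let $d_k(n)$ be the number of ordered factorizations of $n$ into $k$ positive integers, and let
\begin{equation*}
\Delta_k(x)=\sum_{n\le x}d_k(n)-\operatorname*{Res}_{s=1}\,\zeta(s)^k\frac{x^s}{s}.
\end{equation*}
We write $\alpha_k$ for the infimum of all $\alpha$ such that $\Delta_k(x)=O(x^\alpha)$. The Piltz divisor problem is to determine $\alpha_k$, and the expected answer is $(k-1)/(2k)$. Already the statement that $\alpha_k\le1/2$ for all $k$ is equivalent to the Lindel\"of hypothesis. See \cite[Chapter 13]{Ivic} for the history.

Hardy and Littlewood \cite{HL} proved $\alpha_k\le(k-1)/(k+2)$ for $k\ge4$. Heath-Brown \cite{HB81}, using his bound for the twelfth moment of $\zeta$ \cite{HB78}, obtained
\begin{equation}\label{HBbound}
\alpha_k\le\frac12+\frac14\cdot\frac{k-4}{k},\qquad 4\le k\le 8.
\end{equation}
For larger $k$ there have been several later improvements, e.g.\ \cite{IO,BY}. We know of none in the range of \eqref{HBbound}. Put
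\begin{equation*}
\sigma_k=\frac12+\frac{22}{95}\cdot\frac{k-4}{k}\quad(4\le k\le7),\qquad \sigma_8=\frac58-\frac1{2336}.
\end{equation*}
Our main result is the following.

\begin{theorem}\label{main}
For $k=5,6,7,8$ and every $\e>0$ we have
\begin{equation*}
\Delta_k(x)=O_\e(x^{\sigma_k+\e}).
\end{equation*}
\end{theorem}

The exponents compare with \eqref{HBbound} as follows.
\begin{equation*}
\begin{array}{c|l|l}
k&\text{Heath-Brown}&\text{Theorem \ref{main}}\\ \hline
5&11/20=0.55&519/950=0.5463\ldots\\
6&7/12=0.5833\ldots&329/570=0.5771\ldots\\
7&17/28=0.6071\ldots&797/1330=0.5992\ldots\\
8&5/8=0.625&1459/2336=0.6245\ldots
\end{array}
\end{equation*}
Theorem \ref{main} comes from a mean value estimate to the right of the critical line.

\begin{theorem}\label{moments}
Let $k\in[4,7]$ or $k=8$. Uniformly for $\sigma_k\le\sigma\le2$ we have
\begin{equation*}
\int_T^{2T}|\zeta(\sigma+it)|^k\,dt=O_\e(T^{1+\e}).
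\end{equation*}
\end{theorem}

\begin{remark}
The classical range in Theorem \ref{moments} is $\sigma\ge(3k-4)/(4k)$, see \cite[Theorem 8.4]{Ivic}. Thus we pass the abscissa $7/12$ for the sixth moment and $5/8$ for the eighth. Our exponents remain far from the conjectured ones, and we do not improve $\alpha_4\le1/2$.
\end{remark}

\begin{remark}
To improve \eqref{HBbound} one must show that the partial sums of $\zeta(\half+it)$ are large less often than their fourth moment allows, and one must do so for every length $A\le T^{1/2}$. The theorem of Guth and Maynard \cite{GM} achieves this for short sums, but its saving disappears as $A$ approaches $T^{1/2}$. Propositions \ref{top} and \ref{long} cover the long sums.

Moments on the critical line are also the subject of the recent preprint of de Faveri and Pandey \cite{dFP}. We do not use that work and have not compared Proposition \ref{top} with it. The proposition is included as a step towards Theorem \ref{moments}, with no claim of priority on the critical line.
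\end{remark}

\begin{remark}
We work with the Hal\'asz--Montgomery method, Huxley's subdivision \cite{Huxley}, and Heath-Brown's use of Atkinson's formula \cite{HB78}. In the critical case these lead to a bilinear form over about $T^{1/2}$ unknown points, with a phase $\Phi$ of size $T$. For such a form the trivial bound and the $L^2$ bound agree, and both can be attained when $\Phi$ is bilinear. We gain a power of $T$ because the points may be assumed evenly spread, by a theorem of Iwaniec \cite{Iwaniec}, and because $\partial_x\partial_y\log|\Phi_{xy}|\ne0$.

Curvature conditions of this type, named after Blaschke, are familiar from the discretized Elekes--R\'onyai problem \cite{RZ}. We exploit ours by differencing in both variables, in the spirit of the double large sieve \cite{BI}, and then following H\"ormander's proof of the $L^2$ bound for oscillatory integral operators \cite{Hormander}.
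\end{remark}

\begin{remark}
Section \ref{known} collects the results on $\zeta$ that we quote. Sections \ref{bilinear} and \ref{poisson} contain the bilinear estimate and a summation formula. We prove the large value estimates in Sections \ref{critical} and \ref{partial}, and the two theorems in Section \ref{final}.
\end{remark}

\section{Mean values and large values of the zeta function}\label{known}

We fix a small $\e>0$ and let $T$ be large. The notation $X\lss Y$ means $X\ll_\e T^{C\e}Y$ with an absolute constant $C$, and $e(x)=e^{2\pi ix}$. A set is $\delta$-\emph{separated} if any two of its points are at distance at least $\delta$.

Let $V\ge T^\e$. We call $W\subset[T,2T]$ a $V$-\emph{large set} if it is $1$-separated and each $t\in W$ lies within $T^\e$ of a point $t^*$ with $|\zeta(\half+it^*)|\gg V$. By \cite[Lemma 7.1]{Ivic},
\begin{equation*}
|\zeta(\half+it)|^2\ll\log t\,\Big(1+\int_{|u|\le\log^2t}|\zeta(\half+it+iu)|^2\,du\Big).
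\end{equation*}
Hence, for fixed $j\ge2$ and any interval $J\subset[T,2T]$,
\begin{equation}\label{local}
V^j|W\cap J|\lss\int_{J^+}|\zeta(\half+it)|^j\,dt,
\end{equation}
where $J^+$ is the $2T^\e$-neighbourhood of $J$.

\begin{lem}\label{classical}
A $V$-large set satisfies
\begin{align}
|W|&\lss TV^{-4},\label{fourth}\\
|W|&\lss T^2V^{-12},\label{twelfth}\\
|W|&\lss T^{29/13}V^{-178/13}.\label{pair}
\end{align}
\end{lem}
\begin{proof}
The first two bounds follow from \eqref{local}, since the fourth and twelfth moments are $O(T^{1+\e})$ and $O(T^{2+\e})$ \cite{HB78}. By \cite[Theorem 8.2]{Ivic}, every exponent pair $(\kappa,\lambda)$ with $\kappa>0$ gives
\begin{equation*}
|W|\lss TV^{-6}+T^{(\kappa+\lambda)/\kappa}V^{-2(1+2\kappa+2\lambda)/\kappa}.
\end{equation*}
We take the classical pair $(13/31,16/31)$. The second term dominates for $V\le T^{4/25}$. This is the only possible range, because $\zeta(\half+it)\ll t^{13/84+\e}$ \cite{Bourgain}.
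\end{proof}

We need three further results. The first is due to Iwaniec \cite[Theorem 4]{Iwaniec}.

\begin{theorem}\label{iwaniec}
Let $T^{1/2}\le\Delta\le T/4$, and let $J_1,\dots,J_P\subset[T/2,3T]$ be non-overlapping intervals of length $\Delta$. Then
\begin{equation*}
\sum_{p\le P}\int_{J_p}|\zeta(\half+it)|^4\,dt\lss P\Delta+P^{1/2}\Delta^{-1/2}T.
\end{equation*}
\end{theorem}

The second is Heath-Brown's consequence of Atkinson's formula \cite[Lemma 1]{HB78}, in the range given in \cite[Theorem 7.2]{Ivic}. Let
\begin{align*}
2\pi\phi(t,n)&=2t\arsinh\sqrt{\pi n/(2t)}+\sqrt{2\pi nt+\pi^2n^2},\\
S_N(y,t)&=\sum_{N\le n\le y}(-1)^nd_2(n)e(\phi(t,n)).
\end{align*}

\begin{theorem}\label{atkinson}
For $T\le t\le2T$ and $T^\e\le G\le T^{1/3}$ we have
\begin{multline*}
\int_{t-G}^{t+G}|\zeta(\half+iu)|^2\,du\ll G\log T\\
+G\sum_N(TN)^{-1/4}\Big(|S_N(2N,t)|+\frac1N\int_N^{2N}|S_N(y,t)|\,dy\Big),
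\end{multline*}
where $N$ runs over the powers of two with $T^{1/3}\le N\ll TG^{-2}\log^4T$.
\end{theorem}

The third is the large values theorem of Guth and Maynard \cite[Theorem 1.1]{GM}.

\begin{theorem}\label{gm}
Let $N\le T$ and $|b_n|\le1$. If $|\sum_{N\le n\le2N}b_nn^{it}|\ge U$ on a $1$-separated set $W\subset[0,T]$, then
\begin{equation*}
|W|\lss N^2U^{-2}+N^{18/5}U^{-4}+TN^{12/5}U^{-4}.
\end{equation*}
\end{theorem}

We use Theorem \ref{iwaniec} only through the following decomposition.

\begin{lem}\label{spread}
Let $W$ be $V$-large and let $T^{1/2}\le\Delta\le T/4$. After removing $\lss T^2\Delta^{-2}V^{-4}$ points, $W$ is a union of $m\lss\Delta V^{-4}$ sets that are $\Delta$-separated.
\end{lem}
\begin{proof}
Cover $[T,2T]$ by consecutive intervals $J$ of length $\Delta$. Each $J^+$ lies in the union of $J$ and its two neighbours. By \eqref{local} and Theorem \ref{iwaniec}, there is $1\le\Lambda\lss1$ such that any $P$ of the intervals satisfy
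\begin{equation*}
Y:=V^4\sum_J|W\cap J|\le\Lambda(P\Delta+P^{1/2}\Delta^{-1/2}T).
\end{equation*}
Apply this to the intervals with $V^4|W\cap J|>2\Lambda\Delta$. For these $\Lambda P\Delta\le Y/2$, so $Y\le2\Lambda Y^{1/2}T/\Delta$, and $Y\lss T^2\Delta^{-2}$. We remove their points.

Every other interval contains at most $2\Lambda\Delta V^{-4}$ points. The $j$-th points of the even-numbered intervals form a $\Delta$-separated set, and so do the $j$-th points of the odd-numbered ones.
\end{proof}

\section{Bilinear forms over separated sets}\label{bilinear}

Let $X$ and $Y$ be intervals of length at most $1$, and let $F>0$ and $0<\eta\le1$. We consider a smooth real function $\Phi$ on the product of the $1/4$-neighbourhoods of $X$ and $Y$. We assume that $\Phi_{xy}=\pm Fc(x,y)$ there, with
\begin{equation}\label{curvature}
c\asymp1,\qquad \partial_x^i\partial_y^jc\ll_{i,j}\eta\quad(i+j\ge1),\qquad |\partial_x\partial_y\log c|\gg\eta.
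\end{equation}
Implied constants in this section depend only on those in \eqref{curvature}.

\begin{prop}\label{key}
Let $0<\delta\le1$. Suppose that each of $\X\subset X$ and $\Y\subset Y$ is a union of $m$ sets that are $\delta$-separated. If $|a_x|,|b_y|\le1$, then
\begin{multline*}
\sum_{x\in\X}\sum_{y\in\Y}a_xb_y\,e(\Phi(x,y))\\
\ll m^{1/2}(|\X||\Y|)^{3/4}\Big(\frac F\delta+\frac1{\eta\delta^2}\Big)^{1/8}\Big(1+\frac1{F\delta^2}\Big)^{1/4}\log\frac2\delta.
\end{multline*}
\end{prop}

For $m=\eta=1$ and $\delta=F^{-1/2}$ this gives $O(F^{15/16+\e})$, while the trivial bound is $O(F)$.

\begin{proof}
If $\X$ is the disjoint union of $\X_1,\dots,\X_m$, then $\sum_j|\X_j|^{3/4}\le m^{1/4}|\X|^{3/4}$. So we may assume that $m=1$. Put
\begin{equation*}
\rho=\rho_0(1+\eta F\delta)^{-1/2},\qquad \kappa=1+(F\delta^2)^{-1},
\end{equation*}
where $\rho_0$ is a small constant.

\emph{Step 1: differencing.} Cut $X$ and $Y$ into $O(1/\rho)$ intervals $I$ and $J$ of length at most $\rho$. Let $n_I=|\X\cap I|$ and $n_J=|\Y\cap J|$, and ignore the intervals containing no points. Two applications of the Cauchy--Schwarz inequality bound the contribution of $I\times J$ by $(n_In_J)^{1/2}\Sigma_{IJ}^{1/4}$, where
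\begin{align*}
\Sigma_{IJ}&=\sum_{x_1,x_2\in\X\cap I}\ \sum_{y_1,y_2\in\Y\cap J}e(\square\Phi)\ge0,\\
\square\Phi&=\Phi(x_1,y_1)-\Phi(x_1,y_2)-\Phi(x_2,y_1)+\Phi(x_2,y_2).
\end{align*}
By H\"older's inequality the whole bilinear form is at most $(|\X||\Y|)^{3/4}\Sigma^{1/4}$ in absolute value, where $\Sigma=\sum_{I,J}\Sigma_{IJ}/(n_In_J)$. It therefore suffices to prove
\begin{equation}\label{goal}
\Sigma\ll\frac{\kappa}{\eta^{1/2}\delta\rho}\log^2\frac2\delta.
\end{equation}

The terms with $x_1=x_2$ or $y_1=y_2$ contribute $\ll(|\X|+|\Y|)/\rho\ll1/(\delta\rho)$. By symmetry it remains to treat $x_1<x_2$ and $y_1<y_2$. We split the differences into $O(\log^2(2/\delta))$ dyadic ranges and write
\begin{equation*}
(x_1,x_2)=(x,x+Uu),\qquad(y_1,y_2)=(y,y+U'v),
\end{equation*}
with $\delta\le U,U'\le\rho$ and $1\le u,v<2$. Give $p=(x,u)$ the weight $\alpha_p=1/n_I$, and $q=(y,v)$ the weight $\beta_q=1/n_J$. Then $\square\Phi=\pm\lambda\Psi(p,q)$, where $\lambda=FUU'$ and
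\begin{equation}\label{psi}
\Psi=uv\int_0^1\!\!\int_0^1c(x+sUu,y+s'U'v)\,ds\,ds'=uv\,c(x,y)+E.
\end{equation}
The function $E$ and all its derivatives in $x,u,y,v$ are $O(\eta\rho)$. We have to estimate
\begin{equation*}
\sum_q\beta_qH(q),\qquad H(q)=\sum_p\alpha_p\,e(\lambda\Psi(p,q)).
\end{equation*}

\emph{Step 2: almost orthogonality.} For $p=(x,u)$ and $p'=(x',u')$ let
\begin{equation*}
\theta(q)=\lambda(\Psi(p,q)-\Psi(p',q)),\qquad D=\eta\lambda|x-x'|+\lambda|u-u'|.
\end{equation*}
Here $q=(y,v)$ varies continuously, with $y$ within $1/8$ of $Y$ and $1/2\le v\le3$. All derivatives of $\theta$ are $O(D)$. We claim that $|\nabla\theta|\gg D$.

Put $g=uc(x,y)-u'c(x',y)$ and $\ell=\log c$. Then $|u-u'|\ll|g|+\eta|x-x'|$, and
\begin{equation*}
g_y=uc(x,y)\big(\ell_y(x,y)-\ell_y(x',y)\big)+g\,\ell_y(x',y).
\end{equation*}
The last condition in \eqref{curvature} now gives $\eta|x-x'|\ll|g|+|g_y|$. So the gradient of $\lambda vg$ in $(y,v)$ has length $\gg D$. By \eqref{psi} it differs from $\nabla\theta$ by $O(\rho D)$. This proves the claim if $\rho_0$ is small enough. Integration by parts gives
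\begin{equation}\label{orth}
\int\gamma(q)e(\theta(q))\,dq\ll(1+D)^{-3}
\end{equation}
for every smooth $\gamma$ with bounded derivatives and support in the above range.

\emph{Step 3: sampling.} Put $\lambda_1=100(1+\eta\lambda)$ and $\lambda_2=100(1+\lambda)$. Tile the $p$-plane and the $q$-plane by boxes $B$ of size $\lambda_1^{-1}\times\lambda_2^{-1}$, and let
\begin{equation*}
\mathcal E_\alpha=\sum_B\Big(\sum_{p\in B}\alpha_p\Big)^2,\qquad \mathcal E_\beta=\sum_B\Big(\sum_{q\in B}\beta_q\Big)^2.
\end{equation*}
On a box containing one of the points $q$, the Sobolev inequality in each variable gives
\begin{equation*}
\sup_B|H|^2\ll\lambda_1\lambda_2\sum_{i,j\in\{0,1\}}\int_B|\lambda_1^{-i}\lambda_2^{-j}\partial_y^i\partial_v^jH|^2.
\end{equation*}
Since $\Psi_y$ and its derivatives are $O(\eta)$, each of these four normalized derivatives has the form $\sum_p\alpha_p\gamma_p(q)e(\lambda\Psi(p,q))$, where $\gamma_p$ has bounded derivatives. We sum over these boxes, insert a smooth majorant, and expand the square. By \eqref{orth},
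\begin{equation*}
\sum_B\sup_B|H|^2\ll\lambda_1\lambda_2\sum_{p,p'}\frac{\alpha_p\alpha_{p'}}{(1+\lambda_1|x-x'|+\lambda_2|u-u'|)^3}\ll\lambda_1\lambda_2\,\mathcal E_\alpha.
\end{equation*}
Hence, by Cauchy--Schwarz,
\begin{equation}\label{sampled}
\sum_q\beta_qH(q)\ll(\lambda_1\lambda_2\,\mathcal E_\alpha\mathcal E_\beta)^{1/2}.
\end{equation}

\emph{Step 4: counting.} We have $\lambda_1\ll1+\eta F\rho^2\ll1/\delta$. So the points $p$ in one box involve $O(1/(\lambda_1\delta))$ values of $x_1$. Given $x_1$, the point $x_2$ lies in an interval of length $U/\lambda_2\le1/(F\delta)$, which leaves $O(\kappa)$ choices. Moreover $\sum_p\alpha_p^2\ll1/\rho$, because each $I$ contributes at most $1$. The same applies to $q$, and therefore
\begin{equation*}
\mathcal E_\alpha,\ \mathcal E_\beta\ll\frac{\kappa}{\lambda_1\delta\rho}.
\end{equation*}
As $\lambda_2/\lambda_1\le1/\eta$, the right-hand side of \eqref{sampled} is $\ll\kappa/(\eta^{1/2}\delta\rho)$. This proves \eqref{goal}.
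\end{proof}

\section{Poisson summation}\label{poisson}

Fix a smooth function $\omega\ge0$ supported in $[1/8,8]$ and equal to $1$ on $[1/4,4]$. We record the smooth form of van der Corput's $B$-process.

\begin{lem}\label{Bprocess}
Let $g(\xi,z)$ be real and smooth for $\xi\in[1/16,16]$ and $z\in[1/2,3]^2$, with bounded derivatives, $g_\xi\asymp1$ and $-g_{\xi\xi}\asymp1$. For $N\ge1$ and $\lambda\ge0$ we have
\begin{multline*}
\sum_n\omega\Big(\frac nN\Big)e\Big(\lambda g\Big(\frac nN,z\Big)\Big)=\sum_{h\ge1}\Big(\frac Nh\Big)^{1/2}\omega_h\Big(\frac{\lambda}{hN},z\Big)e(\Phi_h)\\
+O\big(N(1+\lambda)^{-2}+N^{-10}\big).
\end{multline*}
Here $\Phi_h$ is the value of $\lambda g(\xi,z)-hN\xi$ at its stationary point. The functions $\omega_h(\mu,z)$ have derivatives bounded uniformly in $h$ and $N$. They vanish unless the stationary point exists and lies in $[1/8,8]$, which forces $\mu\asymp1$.
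\end{lem}
\begin{proof}
By Poisson summation the sum equals $N\sum_{h\in\mathbb Z}\int\omega(\xi)e(\lambda g-hN\xi)\,d\xi$. Integration by parts bounds the term $h=0$ by $O(N(1+\lambda)^{-2})$. For $h\ne0$ it bounds the integral by $O((|h|N)^{-20})$, unless $h\ge1$ and there is a stationary point in $[1/10,10]$. In that case $\lambda\asymp hN$, and we take the stationary phase expansion with large parameter $hN$ up to an error $O((hN)^{-20})$, see \cite[Section 8]{BKY}. Its terms are derivatives of $\omega$ at the stationary point, multiplied by smooth functions of $(\lambda/(hN),z)$.
\end{proof}

\begin{remark}\label{separate}
In both applications $\lambda$ is a constant multiple of $t-t'$, and $z=(t/T,t'/T)\in[1,2]^2$. Multiply $\omega_h$ by a fixed cutoff in $z$ and apply Fourier inversion in its three variables. This writes $\omega_h$ as an integral of products $a_tb_{t'}$, with $|a_t|=|b_{t'}|=1$, against a measure of bounded total mass. So these weights can be removed from a bilinear form at the cost of a constant factor.
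\end{remark}

\section{Large values on the critical line}\label{critical}

\begin{prop}\label{top}
A $V$-large set satisfies $|W|\lss T^{24/17}V^{-132/17}$.
\end{prop}

We first compute the phase that arises. For $t>t'>0$ and $h\ge1$, let $\Phi_h(t,t')$ be the stationary value, over real $n>0$, of $\phi(t,n)-\phi(t',n)-hn$.

\begin{lem}\label{phase}
In the variables $x=(t/T)^{1/2}$ and $y=(t'/T)^{1/2}$ we have
\begin{equation*}
\partial_x\partial_y\Phi_h=-\frac{T}{\pi h}\,c(x,y),\qquad c(x,y)=\Big(1+\frac{\sinh^2\log(x/y)}{h^2}\Big)^{-1/2}.
\end{equation*}
The function $c$ satisfies \eqref{curvature} on $[1/2,2]^2$ with $\eta=h^{-2}$, uniformly in $h$.
\end{lem}
\begin{proof}
Write $\tau=t/(2\pi)$ and $r=(\tau/n+1/4)^{1/2}$, and define $\tau'$ and $r'$ likewise. Differentiation gives
\begin{equation*}
\partial_n\phi=r,\qquad \partial_\tau\phi=2\arsinh\sqrt{\frac{n}{4\tau}}=\log\frac{r+1/2}{r-1/2}.
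\end{equation*}
As $n$ increases, $r-r'$ decreases from $\infty$ to $0$. So there is exactly one stationary point, given by $r-r'=h$. At this point
\begin{equation}\label{quadratic}
\tau\big((r-h)^2-\tfrac14\big)=\tau'\big(r^2-\tfrac14\big).
\end{equation}
The quantity $Z=(\tau-\tau')r-h\tau=\tau r'-\tau'r$ is positive. From \eqref{quadratic} we get
\begin{equation*}
4Z^2=(\tau-\tau')^2+4h^2\tau\tau',\qquad \frac{\partial r}{\partial\tau'}=\frac{r^2-1/4}{2Z}.
\end{equation*}
Since $\partial_\tau\Phi_h=\partial_\tau\phi$ at the stationary point, we obtain $\partial_\tau\partial_{\tau'}\Phi_h=-1/(2Z)$. A change of variables gives the stated formula.

The first two conditions in \eqref{curvature} are clear. With $S=\sinh^2\log(x/y)$ we have
\begin{equation*}
xy\,\partial_x\partial_y\log c=\frac{h^2(1+2S)-S}{(h^2+S)^2}\ge\frac1{h^2+S},
\end{equation*}
which gives the third.
\end{proof}

\begin{proof}[Proof of Proposition \ref{top}]
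Put
\begin{equation*}
G=(V^{64}T^{-7})^{1/17},\qquad\Delta=(TG)^{1/2}.
\end{equation*}
The assertion is $|W|\lss T/(GV^4)$. It follows from \eqref{fourth} if $G\le T^{2\e}$, and from \eqref{twelfth} if $V\ge T^{5/36}$. So we may assume
\begin{equation*}
T^{2\e}\le G\le T^{1/9},\qquad V^2\ge T^{7/32}.
\end{equation*}
In particular $G^3\le\Delta$. Lemma \ref{spread} removes $\lss T/(GV^4)$ points. We may therefore assume that $W$ is a nonempty union of $m\lss\Delta V^{-4}$ sets that are $\Delta$-separated.

Cut $[T,2T]$ into intervals of length $G$, and sort them by parity and by the dyadic size of the number of points they contain. We obtain $\nu\ge1$ and a $G$-separated subset $W'\subset W$ of $R$ points, such that $|W|\lss\nu R$ and each $t\in W'$ has at least $\nu$ points of $W$ within distance $G$. By \eqref{local},
\begin{equation*}
\nu V^2\lss\int_{t-2G}^{t+2G}|\zeta(\half+iu)|^2\,du\qquad(t\in W').
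\end{equation*}
We insert Theorem \ref{atkinson}, in which the term $G\log T$ is negligible, and sum over $W'$. For some $N$ and $y$ we get
\begin{equation*}
R\nu V^2\lss G(TN)^{-1/4}\sum_{t\in W'}|S_N(y,t)|.
\end{equation*}
Write $L=(T/N)^{1/2}$, so that $G\lss L\le T^{1/3}$. By Cauchy--Schwarz there are $|a_t|=1$ with
\begin{equation}\label{HM}
R^2\nu^2V^4\lss\frac{G^2}{L}\,Q,\qquad Q=\sum_n\omega\Big(\frac nN\Big)\Big|\sum_{t\in W'}a_te(\phi(t,n))\Big|^2.
\end{equation}

Expand the square. The terms with $t<t'$ are conjugate to those with $t>t'$. For $t\ge t'$ we have $\phi(t,N\xi)-\phi(t',N\xi)=\lambda g$, where $\lambda=(t-t')/L$ and
\begin{equation*}
g=\frac L\pi\int_0^1\arsinh\sqrt{\frac{\pi N\xi}{2(st+(1-s)t')}}\,ds.
\end{equation*}
This function satisfies the hypotheses of Lemma \ref{Bprocess} uniformly for $N\le T$. Since $W'$ is $G$-separated, we find
\begin{equation*}
Q\ll RN\Big(1+\frac LG\Big)+\sum_{h\ll L}\Big(\frac Nh\Big)^{1/2}|B_h|,\qquad B_h=\sum_{t>t'}a_t\overline{a_{t'}}\,\omega_h\,e(\Phi_h(t,t')).
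\end{equation*}

Let $\Phi$ be a function on $[1/2,2]^2$ with the mixed derivative given in Lemma \ref{phase}. On the convex region $x>y$, the difference $\Phi_h-\Phi$ is a function of $x$ plus a function of $y$, and we absorb it in the coefficients. The condition $t>t'$ can then be dropped, since $\omega_h$ vanishes otherwise. We remove $\omega_h$ by Remark \ref{separate}, and apply Proposition \ref{key} with
\begin{equation*}
X=Y=[1,\sqrt2],\qquad F=T/(\pi h),\qquad\eta=h^{-2},\qquad\delta\asymp\Delta/T.
\end{equation*}
Here $1/(F\delta^2)\asymp h/G$ and $1/(\eta F\delta)\asymp h^3/\Delta\le(h/G)^3$. Thus
\begin{equation*}
B_h\lss m^{1/2}R^{3/2}\Big(\frac{T^2}{h\Delta}\Big)^{1/8}\Big(1+\frac hG\Big)^{5/8}.
\end{equation*}
We sum over $h$ and use $N=T/L^2$. Then \eqref{HM} becomes
\begin{equation*}
R\nu^2V^4\lss\frac{G^2T}{L^3}\Big(1+\frac LG\Big)+\frac{G^2(TmR)^{1/2}}{L^{3/2}}\Big(\frac{T^2}{L\Delta}\Big)^{1/8}\Big(1+\frac LG\Big)^{5/8}.
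\end{equation*}
Both terms decrease with $L$, so we may replace $L$ by $G$. Inserting $m$ and $\Delta$ gives
\begin{equation*}
R\nu^2V^4\lss TG^{-1}+G^{9/16}T^{15/16}V^{-2}R^{1/2}.
\end{equation*}
Therefore
\begin{equation*}
|W|\lss\nu R\lss TG^{-1}V^{-4}+G^{9/8}T^{15/8}V^{-12},
\end{equation*}
and our choice of $G$ makes the two terms equal.
\end{proof}

\section{Large values of partial sums}\label{partial}

Let $w$ be smooth and supported in $[1/2,2]$. For $1\le A\le T^2$ put
\begin{equation*}
Z_A(t)=\sum_nw(n/A)\,n^{-1/2-it}.
\end{equation*}
Implied constants may depend on bounds for the derivatives of $w$. Throughout this section $V\ge T^\e$, and $W\subset[T,2T]$ is a $1$-separated set on which $|Z_A|\ge V$.

By Mellin inversion and a shift of the contour,
\begin{equation*}
Z_A(t)=\frac1{2\pi}\int_{|u|\le T^\e}\widetilde w(iu)A^{iu}\zeta(\half+it+iu)\,du+O(T^{-1}),
\end{equation*}
since the rapid decay of the Mellin transform $\widetilde w$ makes the pole and the tails negligible. Hence $W$ is $V$-large, and all the estimates above apply to it. They take no account of $A$, however. The next one does.

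\begin{prop}\label{long}
Let $M=A^2$ and suppose that $T^{3/4}\le M\le T$. Then
\begin{equation*}
|W|\lss MV^{-4}+T^{19/16}M^{1/4}V^{-8}.
\end{equation*}
\end{prop}
\begin{proof}
Let $1\le K\le T/M$ and $\Delta=(TK)^{1/2}$. Note that $\Delta\le T^{5/8}$. By Lemma \ref{spread}, after removing $\lss T/(KV^4)$ points, $W$ is a union of $m\lss\Delta V^{-4}$ sets that are $\Delta$-separated. Cover $[T,2T]$ by $O(T/(KM))$ intervals of length $KM$. Let $W'$ be the set of remaining points in one of them, and let $R=|W'|$.

We have $Z_A(t)^2=\sum_nb_nn^{-it}$, where $b_n$ is supported in $[M/4,4M]$ and $\sum_n|b_n|^2\lss1$. By Cauchy--Schwarz there are $|a_t|=1$ with
\begin{equation*}
R^2V^4\lss\sum_n\omega\Big(\frac nM\Big)\Big|\sum_{t\in W'}a_t\Big(\frac nM\Big)^{it}\Big|^2.
\end{equation*}
We expand the square and apply Lemma \ref{Bprocess} with $g=\log\xi$ and $\lambda=(t-t')/(2\pi)$. This gives
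\begin{equation}\label{HM2}
R^2V^4\lss RM+\sum_{h\ll K}\Big(\frac Mh\Big)^{1/2}|B_h|,
\end{equation}
where now
\begin{equation*}
B_h=\sum_{t>t'}a_t\overline{a_{t'}}\,\omega_h\Big(\frac{\lambda}{hM}\Big)e\Big(\lambda\log\frac{\lambda}{hM}-\lambda\Big).
\end{equation*}

Only pairs with $t-t'\asymp hM$ occur in $B_h$. Cut the line into intervals of length $H=c_0hM$, where $c_0$ is a small constant. If a pair of intervals $J,J'$ contributes, then $2H\le t-t'\ll H$ on $J\times J'$. In particular each interval belongs to $O(1)$ such pairs. In the variables $x=t/H$ and $y=t'/H$ the phase has mixed derivative
\begin{equation*}
-\frac{H}{2\pi}\,c(x,y),\qquad c=\frac1{x-y},\qquad\partial_x\partial_y\log c=-\frac1{(x-y)^2}.
\end{equation*}
So \eqref{curvature} holds with $\eta=1$ and $F=H/(2\pi)$. The separation is $\delta=\Delta/H\le1$, and $F\delta\ge F\delta^2\gg T/M\ge1$. We use Remark \ref{separate} and Proposition \ref{key} on each pair, and obtain
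\begin{equation*}
B_h\lss m^{1/2}\Big(\frac{H^2}\Delta\Big)^{1/8}\sum_J|W'\cap J|^{3/2}\lss\Delta^{3/8}V^{-2}(hM)^{1/4}R^{3/2}.
\end{equation*}
Now \eqref{HM2} yields $RV^4\lss M+(KM)^{3/4}\Delta^{3/8}V^{-2}R^{1/2}$, that is,
\begin{equation*}
R\lss MV^{-4}+K^{15/8}M^{3/2}T^{3/8}V^{-12}.
\end{equation*}
Write $P=M^{1/4}T^{3/16}$. Summing over the intervals of length $KM$ and restoring the removed points, we get
\begin{equation*}
|W|\lss TK^{-1}V^{-4}+K^{7/8}P^2TV^{-12}.
\end{equation*}
If $V^4\ge P$, we choose $K=\min(V^4/P,\,T/M)$ and find $|W|\lss MV^{-4}+TPV^{-8}$, as required. If $V^4<P$, this bound follows from \eqref{fourth}.
\end{proof}

\begin{lem}\label{all}
For all $1\le A\le T^2$ we have
\begin{equation*}
|W|\lss A^2V^{-4}+TA^{88/95}V^{-8}.
\end{equation*}
\end{lem}
\begin{proof}
Let $M=A^2$. If $M\ge T$, the mean value theorem for the Dirichlet polynomial $Z_A^2$ gives $|W|\lss MV^{-4}$.

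If $T^{95/108}\le M\le T$, then $T^{3/16}M^{1/4}\le M^{44/95}$, and we use Proposition \ref{long}.

If $M\le T^{95/108}$, we split $M^{1/2}Z_A^2$ into four dyadic pieces, whose coefficients are $\lss1$. Theorem \ref{gm} gives
\begin{equation*}
|W|\lss MV^{-4}+(M^{8/5}+TM^{2/5})V^{-8}.
\end{equation*}
Both terms in the bracket are at most $TM^{44/95}$.
\end{proof}

\section{Moments and divisor sums}\label{final}

\begin{lem}\label{partialmoments}
For $1\le A\le T^2$ we have
\begin{align*}
\int_T^{2T}|Z_A(t)|^k\,dt&\lss TA^{22(k-4)/95}\qquad(4\le k\le7),\\
\int_T^{2T}|Z_A(t)|^8\,dt&\lss TA^{291/292}.
\end{align*}
\end{lem}
\begin{proof}
By H\"older's inequality we need only consider $k=4,7,8$. The points where $|Z_A|\le T^\e$ contribute $\lss T$. After a dyadic decomposition it suffices to prove the stated bounds for $V^k|W|$, with $V$ and $W$ as in Section \ref{partial}. The case $k=4$ is \eqref{fourth}. For the other two we use Lemma \ref{all}.

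Suppose first that $|W|\lss TA^{88/95}V^{-8}$. This is sufficient for $k=8$. Its geometric mean with \eqref{fourth}, with weights $3/4$ and $1/4$, is $|W|\lss TA^{66/95}V^{-7}$, which is the bound for $k=7$.

Otherwise $|W|\lss A^2V^{-4}$. We combine this with Proposition \ref{top} and \eqref{twelfth}:
\begin{equation*}
|W|\lss\Big(\frac{A^2}{V^4}\Big)^{\frac{11}{32}}\Big(\frac{T^{24/17}}{V^{132/17}}\Big)^{\frac{17}{32}}\Big(\frac{T^2}{V^{12}}\Big)^{\frac4{32}}=\frac{TA^{11/16}}{V^7}.
\end{equation*}
Since $11/16<66/95$, this settles $k=7$. With \eqref{pair} in place of \eqref{twelfth} we get
\begin{equation*}
|W|\lss\Big(\frac{A^2}{V^4}\Big)^{\frac{291}{584}}\Big(\frac{T^{24/17}}{V^{132/17}}\Big)^{\frac{85}{584}}\Big(\frac{T^{29/13}}{V^{178/13}}\Big)^{\frac{208}{584}}=\frac{TA^{291/292}}{V^8},
\end{equation*}
which settles $k=8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
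Let $\Omega$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $A_0$ be the largest power of two not exceeding $T^2$. For $T\le t\le2T$ and $1/2\le\sigma\le2$, Mellin inversion gives
\begin{equation*}
\zeta(\sigma+it)=\sum_n\frac{\Omega(n/A_0)}{n^{\sigma+it}}+O(1)=\sum_{A=1,2,4,\dots,A_0}A^{1/2-\sigma}Z_A(t)+O(1).
\end{equation*}
Here $Z_A$ is formed with $w(y)=(\Omega(y)-\Omega(2y))y^{1/2-\sigma}$, whose derivatives are bounded uniformly in $\sigma$. Lemma \ref{partialmoments} says exactly that
\begin{equation*}
\int_T^{2T}|Z_A(t)|^k\,dt\lss TA^{k(\sigma_k-1/2)}.
\end{equation*}
There are $O(\log T)$ values of $A$, and $\e$ is arbitrary. So the theorem follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We integrate the bound of Theorem \ref{moments} over $\sigma$. This shows that there is $T\in[x,2x]$ with
\begin{equation*}
\int_{\sigma_k}^2|\zeta(\sigma+iT)|^k\,d\sigma\ll x^\e.
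\end{equation*}
By Perron's formula,
\begin{equation*}
\sum_{n\le x}d_k(n)=\frac1{2\pi i}\int_{1+\e-iT}^{1+\e+iT}\zeta(s)^k\frac{x^s}s\,ds+O(x^{2\e}).
\end{equation*}
Move the contour to $\Re s=\sigma_k$. The pole at $s=1$ gives the main term, and the horizontal segments contribute $O(x^{2\e})$ by the choice of $T$. Theorem \ref{moments}, applied on dyadic ranges of $t$, bounds the vertical segment by
\begin{equation*}
x^{\sigma_k}\int_{-T}^T\frac{|\zeta(\sigma_k+it)|^k}{|\sigma_k+it|}\,dt\ll x^{\sigma_k+\e}.\qedhere
\end{equation*}
\end{proof}

\end{document}
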